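# Classification of C\*-algebras of real rank zero and finite nuclear dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the separable C\*-algebras of real rank zero and finite nuclear dimension whose ideals satisfy the UCT. More generally, it suffices that the algebra be nuclear with almost unperforated Murray–von Neumann semigroup. The invariant is this semigroup together with ideal-related KK-theory. The ideal lattice is arbitrary, $\mathcal Z$-stability is not assumed, and finite, infinite and elementary subquotients may occur together. We deduce that the latticed total K-theory is complete for two large subclasses.

## 1. Introduction

### 1.1. Background

Elliott's programme began with non-simple C\*-algebras of real rank zero [El]. For simple algebras it has reached a definitive form (see [CGSTW]). For non-simple algebras of real rank zero, the available theorems are of three kinds.

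- Dadarlat and Gong [DG] classified a class of inductive limits by ordered total K-theory.
- Kirchberg classified the separable nuclear $\mathcal O_\infty$-stable algebras by ideal-related KK-theory [Ki, Ga2].
- Extension theory treats some algebras with both finite and infinite parts, under fullness conditions [ERR].

An, Li and Liu [ALL] introduced the latticed total K-theory $\underline V$ as a step towards a theorem covering all three kinds. They used it to classify certain unital extensions with simple quotient and trivial boundary maps.

Two difficulties stand in the way of a general theorem. First, the natural algebraic invariants are incomplete. This is so for total K-theory [AL], for the total K-theory of all ideals [AEGL], and for filtrated K-theory [ARR]. Second, the methods of the simple case rely on $\mathcal Z$-stability. This fails as soon as there is an elementary subquotient, as in many AF algebras, graph algebras and extensions. The recent $\mathcal Z$-stability theorems [EHS+, OA] accordingly exclude such subquotients.

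### 1.2. The invariant

Let $V(A)$ be the Murray–von Neumann semigroup of $A$. It is *almost unperforated* if $(m+1)x\le my$ implies $x\le y$. Denote by $\mathcal C$ the class of separable nuclear C\*-algebras $A$ of real rank zero such that $V(A)$ is almost unperforated and every ideal of $A$ satisfies the UCT.

For $A,B\in\mathcal C$, an isomorphism $\gamma:V(A)\to V(B)$ identifies the ideal lattices. Both algebras then become C\*-algebras over $X=\operatorname{Prim}A$. We call $\alpha\in\mathrm{KK}(X;A,B)$ *compatible with $\gamma$* if, for every $x\in V(A)$, it sends the class of $x$ to the class of $\gamma(x)$ in $\mathrm K_0$ of the ideal generated by $\gamma(x)$.

### 1.3. Main results

**Theorem 1.1.** *Let $A,B\in\mathcal C$. An isomorphism $\gamma:V(A)\to V(B)$ is induced by an isomorphism $A\otimes\mathcal K\to B\otimes\mathcal K$ if and only if some invertible element of $\mathrm{KK}(X;A,B)$ is compatible with $\gamma$. If moreover $A,B$ are unital and $\gamma[1_A]=[1_B]$, then $A\cong B$.*

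**Theorem 1.2.** *If $A$ is separable, of real rank zero and of finite nuclear dimension, then $V(A)$ is almost unperforated.*

Thus $\mathcal C$ contains all AF algebras, the A$\mathcal{HD}$ algebras of real rank zero, and the extensions studied in [ALL]. By [EFS] it contains the algebras of countable graphs with Condition (K). By [Rø] it contains every separable nuclear $\mathcal Z$-stable algebra of real rank zero whose ideals satisfy the UCT.

Recall that $A$ is *K-pure* if $\underline{\mathrm K}(I)\to\underline{\mathrm K}(A)$ is injective for every ideal $I$.

**Theorem 1.3.** *Let $A,B\in\mathcal C$. Suppose that either*

1. *$A$ is K-pure, or*
2. *$A$ has finitely many ideals, and each extension $0\to I\to A\to A/I\to0$ has trivial boundary maps.*

*Then $A\otimes\mathcal K\cong B\otimes\mathcal K$ if and only if $\underline V(A)\cong\underline V(B)$. In the unital case, $A\cong B$ if and only if there is such an isomorphism preserving the class of the unit.*

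We follow Schafhauser's strategy [Sc, CGSTW] of solving a tracial problem and then lifting the solution by KK-theory. Three things replace simplicity and $\mathcal Z$-stability.

- An AF subalgebra approximates every corner of $A$ uniformly in trace (Theorem 3.4). The proof combines Popa's local quantization [Po] with the greedy tiling of Ornstein and Weiss [OW]. Related tracial results in the type II$_1$ setting are in [EHS+, OA].
- A family of infinitesimal ideals replaces the trace-kernel ideal. Its KK-theory splits into a type I part and a rational part (Proposition 4.4).
- An absorption lemma (Lemma 5.3) plays the role of Matui and Sato's property (SI) [MS].

Section 2 contains preliminaries and the proof of Theorem 1.2. Section 3 constructs the AF subalgebra, and Section 4 treats the infinitesimal ideals. Section 5 classifies homomorphisms. Theorems 1.1 and 1.3 are proved in Section 6.

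## 2. Preliminaries

### 2.1. Terminology and notation

**Notation 2.1.** Ideals are closed and two-sided, and ideals of $A$ are identified with those of $A\otimes\mathcal K$. We often write $p$ for the class of a projection $p$, and $I_p$ for the ideal it generates. We write $x<_sy$ if $(m+1)x\le my$ for some $m$. The set of tracial states, possibly empty, is $\mathcal T(A)$, and $\|x\|_\tau=\tau(x^*x)^{1/2}$.

For $d\ge1$, let $A^{[d]}(p)$ be the ideal generated by the projections $g$ with $dg\le p$ in $V(A)$. Thus $A^{[1]}(p)=I_p$.

**Facts 2.2.** Let $A$ have real rank zero.

**(R1)** Hereditary subalgebras have real rank zero and approximate units of projections. Projections and matrix units lift from quotients, also under prescribed projections. The monoid $V(A)$ has refinement, and its order ideals correspond to the ideals of $A$ [BP, Zh].

**(R2)** If $A$ is unital, $c\ge0$ and $0<s<t$, there is a projection $f$ with $fcf\le tf$ and $(1-f)c(1-f)\ge s(1-f)$. (Approximate $c$ by an element with finite spectrum.)

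**(R3)** A unital $A$ is an exchange ring [AGOP, Theorem 7.2]. So, given projections $g$ and $e_1,\dots,e_n$ with $\sum e_i=1$, there are projections $g_i\le e_i$ with $A=(1-g)A\oplus\bigoplus g_iA$. This implies $\|g-\sum g_i\|<1$.

**(R4)** For unital $A$, every unitary in $U_0(A)$ is a limit of unitaries with finite spectrum [Li1]. If $V(A)$ is separative, then $U(A)/U_0(A)\to\mathrm K_1(A)$ is bijective [AGOR].

**(R5)** If $A$ is nuclear, states on $V(pAp)$ come from traces [BR, Ha]. Hence, if $x,y\in V(I_p)$, $y$ is full in $I_p$, and $\tau(x)<\tau(y)$ for all $\tau\in\mathcal T(pAp)$, then $x<_sy$ (see [Rø, Section 3]).

**Lemma 2.3.** *If $A$ is separable of real rank zero, every subquotient of $I_p/A^{[d]}(p)$ is AF with free $\mathrm K_0$-group.*

*Proof.* Suppose the corner of this quotient at $p$ had an irreducible representation of dimension at least $d$. Glimm's lemma and (R1) would give $d$ orthogonal, equivalent, non-zero projections in the corner. They would lift under $p$, contradicting the definition of $A^{[d]}(p)$.

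So the corner is subhomogeneous. Each of its subquotients has a finite composition series of homogeneous algebras over zero-dimensional spaces. These are AF with free $\mathrm K_0$-groups, and both properties pass to extensions. ∎

### 2.2. Refinement monoids

**Facts 2.4.** In a refinement monoid, $a+b=nc$ implies that
$$c=\sum_{j=0}^nc_j,\qquad a=\sum jc_j,\qquad b=\sum(n-j)c_j$$
for suitable $c_j$ [We, Lemma 1.9]. This has two consequences.

**(W1)** If $a\le nc$, there is $g$ with $g\le a$, $g\le c$ and $a\le ng$. Moreover, for every $m$ we can write $a=my+r$ with $r\le mg$.

**(W2)** If $(m+n)x\le u+v$, then $x=x'+x''$ with $mx'\le u$ and $nx''\le v$.

**Lemma 2.5.** *If $2nx_j\le y$ for $j=1,\dots,r$, there is $z$ with $nz\le y$ and $nx_j\le nz$ for all $j$.*

*Proof.* Suppose $z$ works for the indices below $j$, and write $y=nz+w$. By (W2), $x_j=x'+x''$ with $nx'\le nz$ and $nx''\le w$. Replace $z$ by $z+x''$. ∎

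**Lemma 2.6.** *An almost unperforated refinement monoid is separative. That is, if $a+c=b+c$ and $c\le Na$, $c\le Nb$ for some $N$, then $a=b$.*

*Proof.* Splitting $c$ and cancelling one piece at a time, we may assume $c\le a,b$. By [AGOP, Lemma 2.7] there is a refinement
$$a=d+a_1,\qquad b=d+b_1,\qquad c=a_1+c_1=b_1+c_1$$
with $c_1\le a_1,b_1$. Thus $a+c_1=b+c_1$ and $2c_1\le c$.

Using this twice, we may assume $4c\le a,b$. Write $a=c+a'$ and $b=c+b'$ with $2c\le a',b'$, so that $a'+2c=b'+2c$. Two more applications give $a'+c'=b'+c'$ with $4c'\le2c$. Then $c'\le c$, and so $a=b$. ∎

The simple cases of Lemma 2.6 and of the following argument are in [AP] and [OPR].

*Proof of Theorem 1.2.* By Robert's theorem [Ro], there is $M$ such that
$$x<_sy\ \Longrightarrow\ x\le My. \tag{2.1}$$

*Step 1.* Put $n=M(M+1)$ and $K=2nM$. We claim that $Kx<_sy$ implies $x\le y$. By (2.1) and (W2), $x=x_1+\dots+x_M$ with $2nx_j\le y$. Lemma 2.5 gives $z$ with $nz\le y$ and $nx\le nMz$. Hence $x<_s(M+1)z$, and (2.1) gives $x\le nz\le y$.

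*Step 2.* Suppose $(m+1)x\le my$. Normalize traces at $y$, and choose $L$ with $(2MK+1)/L<1/(m+1)$.

By Lemma 2.3, modulo $A^{[2L]}(y)$ we have $y=x+w$ and $y\le(m+1)w$ for some $w$. By Lemma 2.5, these relations already hold modulo $I_z$ for some $z$ with $Lz\le y$. Refinement then gives
$$x=d+x',\qquad y=d+y'+z,\qquad x'\in I_z,\qquad y'+z\text{ full in }I_y .$$
For every trace, $\tau(y')-\tau(x')\ge1/(m+1)-1/L>0$. By (R5) and (2.1), $x'\le M(y'+z)$. By (W1) there is $g=g_1+g_2\le x'$ with $g_1\le y'$, $g_2\le z$ and $x'\le Mg$.

Move $g_1$ from $x'$ and $y'$ into $d$. The displayed properties persist, and $\tau(x')$ is replaced by at most $(1-1/M)\tau(x')+1/L$. After finitely many moves, $\tau(x')\le2M/L$ for all $\tau$. Then $Kx'<_sy'+z$ by (R5), and Step 1 gives $x\le y$. ∎

### 2.3. Sequence algebras

**Notation 2.7.** Put $C_\infty=\ell^\infty(C)/c_0(C)$, $C^{(0)}=C$ and $C^{(k+1)}=(C^{(k)})_\infty\supset C^{(k)}$. Elements of $C^{(k)}$ are represented by bounded families $(x_s)_{s\in\mathbb N^k}$, and $n(s)$ denotes the outermost index. Relations between classes of projections can be checked coordinatewise, off a negligible set. Real rank zero and almost unperforation pass to $C^{(k)}$.

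Let $B$ be stable of real rank zero and let $E=B^{(k)}$ with $k\ge1$. Isometries in $\mathcal M(B)$ give the following facts.

- Every countably generated Hilbert module $\mathcal H$ over an ideal of $E$ can be realized as a closed right ideal of $E$, so that $\mathcal K(\mathcal H)\subset E$.
- Equivalent projections of $E$ are unitarily equivalent in $\widetilde E$.
- Every separable subset of $E$ is annihilated by $u^*$ for some isometry $u\in\mathcal M(B)^{(k)}$.

By stability and (R4), $\mathrm K_*$ commutes with products of ideals of $B$ or of $E$.

### 2.4. KK-theory with finitely many ideals

**Notation 2.8.** For a finite set $Y$, a *$Y$-algebra* is a C\*-algebra $C$ with ideals $C_i$, $i\in Y$. Equivalently, it is a C\*-algebra over the finite space of subsets of $Y$. For $T\subset Y$ put
$$C_T=\bigcap_{i\in T}C_i,\qquad C[T]=C_T\Big/\sum_{i\notin T}C_T\cap C_i .$$
The group $\mathrm{KK}(Y;A,C)$ consists of homotopy classes of Kasparov modules $\mathcal E$ with $A_i\mathcal E\subset\overline{\mathcal EC_i}$; see [MN]. For non-separable $C$ we take the direct limit over separable subalgebras.

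Listing the subsets $T_j\subset Y$ by decreasing size gives ideals $A^j=\sum_{l\le j}A_{T_l}$ with $A^j/A^{j-1}=A[T_j]$. If $A$ is nuclear, a Choi–Effros lift $A[T_j]\to A_{T_j}$ is an equivariant splitting, so these extensions give long exact sequences. By [MN, Proposition 3.13],
$$\mathrm{KK}^*(Y;A[T],C)=\mathrm{KK}^*(A[T],C_T).$$

Let $C'\subset C$ be $Y$-algebras with each $C'_i$ an ideal of $C$ contained in $C_i$. We do not assume $C'_i=C'\cap C_i$. Define $M=\{f\in C_0((0,1],C):f(1)\in C'\}$, and define $M_i$ likewise from $C_i'\subset C_i$. With $\Sigma$ denoting suspension, put
$$\mathrm{KK}^*(Y;A,C/C'):=\mathrm{KK}^*(Y;\Sigma A,M).$$
These groups fit into the usual exact sequences of pairs and triples. For the domain $A[T]$ they equal $\mathrm{KK}^*(A[T],C_T/C'_T)$.

**Lemma 2.9.** *Let $A\in\mathcal C$ be a $Y$-algebra.*

*(a) Suppose that for each $T$, elements of $\mathrm{KK}^0(A[T],C_T/C'_T)$ are determined by their action on $\mathrm K_0$. Then an element of $\mathrm{KK}^0(Y;A,C/C')$ that vanishes on every $\mathrm K_0(A_T)$ is zero. Also, each restriction map $\mathrm{KK}^1(Y;A^j,C/C')\to\mathrm{KK}^1(Y;A^{j-1},C/C')$ is onto.*

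*(b) If $\mathrm K_*(\prod_nC^n_T)=\prod_n\mathrm K_*(C^n_T)$ for all $T$, then $\mathrm{KK}^*(Y;A,\prod C^n)=\prod\mathrm{KK}^*(Y;A,C^n)$. The same holds for relative groups.*

*Proof.* (a) Let $T=T_j$. By (R1), $\mathrm K_0(A_T)\to\mathrm K_0(A[T])$ is onto. So the composite
$$\mathrm{KK}^0(A[T],C_T/C'_T)\to\mathrm{KK}^0(Y;A^j,C/C')\to\operatorname{Hom}(\mathrm K_0(A_T),\mathrm K_0(C_T/C'_T))$$
is injective. Exactness gives the second assertion, and induction on $j$ gives the first.

(b) For $A[T]$ this follows from the UCT. Now use the filtration and the five lemma. ∎

**Notation 2.10.** A *$Y$-representation over $C$* is an equivariant homomorphism from $A$ to the adjointable operators on a countably generated Hilbert $C$-module. A *Cuntz pair* consists of two such representations on the same module, with compact difference. Every even class is given by a Cuntz pair. The class is unchanged on passing to an invariant closed submodule that contains the ranges of the differences.

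An *odd cycle* is a $Y$-representation on $\mathcal H\oplus\mathcal H'$ with compact off-diagonal entries.

The next lemma is an elementary form of the stable uniqueness theorems of [Li2, DE].

**Lemma 2.11.** *Let $S\subset A$ be finite and $\varepsilon>0$.*

*(a) Let $(\phi,\psi)$ be a Cuntz pair of class zero. There are a $Y$-representation $\pi$ and a unitary $w$, with $w-1$ compact, such that $\|w(\phi\oplus\pi)(a)w^*-(\psi\oplus\pi)(a)\|<\varepsilon$ for $a\in S$.*

*(b) Let $\chi$ be the upper left corner of an odd cycle of class zero. There are a $Y$-representation $\pi$ and a $*$-preserving equivariant linear map $\kappa$ into the compact operators, with $\|\kappa\|\le3$, such that $(\chi\oplus\pi)+\kappa$ is $\varepsilon$-multiplicative on $S$.*

*Proof.* Take a null-homotopy. Add zero representations, dilate its Fredholm operator to a unitary, and apply Kasparov's stabilization theorem. This gives a strictly continuous path of cycles of the given type on a fixed module, with norm-continuous compact parts. It runs from the given cycle plus zero to zero. Below, $0=t_0<\dots<t_m=1$ is a sufficiently fine partition.

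(a) Write the path as $(\phi_t,\psi_t)$. Choose a norm-continuous path $e_t$ of compact positive contractions which almost commutes with $\phi_t(S),\psi_t(S)$ and is almost a unit for their differences. Let $w_t$ be the $2\times2$ rotation through the angle $\pi e_t/2$.

The paths $e_t\phi_t(a)$ and $e_t\psi_t(a)$ are norm-continuous. Hence, for $s$ near $t$, $w_t$ approximately conjugates $\phi_t\oplus\psi_s$ to $\psi_t\oplus\phi_s$ on $S$. Start from $\bigoplus_{i<m}(\phi_{t_i}\oplus\psi_{t_{i+1}})$. Apply these rotations first to the displayed pairs, and then, with $s=t$, to the adjacent pairs with index $t_i$, $0<i<m$. This replaces $\phi_0$ by $\psi_0$ and restores all other summands.

(b) Write the path as $\Pi_t=\begin{pmatrix}\chi_t&b_t\\c_t&\chi'_t\end{pmatrix}$. Let $\Pi_{t,s}$ be the same matrix with $\chi'_s$ in place of $\chi'_t$. Since $b_t,c_t$ are norm-continuous and compact, $\Pi_{t,s}$ is approximately multiplicative for $s$ near $t$. Modulo compact operators, $\bigoplus_{i<m}\Pi_{t_i,t_{i+1}}$ equals $\chi_0\oplus\bigoplus_{0<i<m}\Pi_{t_i}\oplus0$. ∎

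## 3. A tracially dense AF subalgebra

In this section $A$ is separable, unital, nuclear and of real rank zero. Finite-dimensional subalgebras contain the unit unless another unit is named, and $D$ denotes a commutative one.

### 3.1. Enlarging finite-dimensional subalgebras

**Lemma 3.1.** *Let $F\supset D$ be finite-dimensional and let $g\in D'\cap A$ be a projection. There is a unitary $u\in D'\cap A$ such that $F$ and $u^*gu$ generate a finite-dimensional algebra, and $\|u-1\|_\tau\le4\tau(g)^{1/2}$ for every trace $\tau$.*

*Proof.* If $\|g-g'\|<1$, the canonical unitary $v$ conjugating $g'$ to $g$ satisfies $|v-1|\le\sqrt2\,|g-g'|$. Hence $\|v-1\|_\tau\le2\tau(g)^{1/2}$.

Let $(e_i)$ be diagonal matrix units of $F$ refining $D$. By (R3) in $D'\cap A$, such a unitary conjugates $g$ to $\sum g_i$ with $g_i\le e_i$.

Now treat the $g_i$ one at a time. Apply (R3) in $e_iAe_i$ to the partition generated by the copies, under the matrix units, of the projections already treated. This makes $g_i$ commute with those copies. The sum of the unitaries used in this second stage is again within $2\tau(g)^{1/2}$ of $1$ in $\|\cdot\|_\tau$. ∎

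**Lemma 3.2.** *Let $S$ be a finite set of self-adjoint contractions and $\varepsilon>0$. There are a finite-dimensional $F\supset D$ and elements $\hat b\in F$ with $\|b-\hat b\|_\tau\le\varepsilon$ for all $b\in S$ and all $\tau\in\mathcal T(A)$.*

*Proof. Step 1: one trace.* Let $M=\pi_\tau(A)''$. After a finite central partition and the removal of projections of small trace, the minimal projections of $D$ are sums of copies of one projection $e\in M$. The algebra $eMe$ is hyperfinite [Co]. So $S$ is approximated in $\|\cdot\|_\tau$ by self-adjoint contractions in a finite-dimensional subalgebra of $M$ containing the image of $D$.

The map from $\ell^\infty(A)$ to the tracial ultrapower $M^\omega$ is onto. Lift the matrix units of this subalgebra, keeping the diagonal ones under the appropriate projections of $D$. A suitable coordinate of the lift, together with $D$, gives the conclusion for the single trace $\tau$, with self-adjoint contractions $\hat b$.

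*Step 2: a definite proportion of every trace.* Let $0<\delta\le1/16$. We find a projection $e\in D'$, a finite-dimensional algebra with unit $e$ containing $De$, and elements $\hat b$ in it, such that
$$\tau(e)\ge\delta/2,\qquad\|be-\hat b\|_\tau^2\le2600\,\delta\,\tau(e)\qquad(\tau\in\mathcal T(A)). \tag{3.1}$$

By Step 1 and compactness, there are $F_1,\dots,F_m\supset D$ and self-adjoint contractions $b_j\in F_j$ with the following property. Putting $c_j=\sum_{b\in S}(b-b_j)^2$, every $\tau$ satisfies $\tau(c_j)<\delta/4$ for some $j$.

Start with $e_0=0$, and suppose the projection $e_{j-1}\in D'$ has been constructed. Average $c_j+e_{j-1}$ over the unitary group of $F_j$ and apply (R2) in $F_j'\cap A$. This gives a projection $f_j\in F_j'$ such that, for all $\tau$,
$$\tau(f_j(c_j+e_{j-1}))\le2\delta\tau(f_j),\qquad\tau((1-f_j)(c_j+e_{j-1}))\ge\delta\tau(1-f_j). \tag{3.2}$$
By (R2) again, choose a projection $g\le f_j$ in $D'$ with $\|e_{j-1}(f_j-g)\|^2\le1/2$ and $ge_{j-1}g\ge g/4$. Then $\tau(g)\le8\delta\tau(f_j)$.

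Lemma 3.1, applied in $f_jAf_j$, gives a unitary $u$ and a finite-dimensional $\widetilde F_j\supset F_jf_j$ containing $u^*gu$. Let $v$ be the polar part of $(1-e_{j-1})(f_j-g)$. Then
$$\|v-(f_j-g)\|_\tau^2\le2\tau(e_{j-1}(f_j-g))\le4\delta\tau(f_j).$$
Thus $w_j=vu\in D'$ is a partial isometry with
$$w_j^*w_j\in\widetilde F_j,\qquad w_jw_j^*\perp e_{j-1},\qquad\tau(w_j^*w_j)\ge\tau(f_j)/2,\qquad\|w_j-f_j\|_\tau\le17(\delta\tau(f_j))^{1/2}.$$
Put $e_j=e_{j-1}+w_jw_j^*$.

Take $e=e_m$, the algebra $\bigoplus w_j\widetilde F_jw_j^*$, and $\hat b=\sum w_jb_jw_j^*$. Since $f_j$ commutes with $b_j$, we have
$$\|bw_j-w_jb_j\|_\tau\le2\|w_j-f_j\|_\tau+\|(b-b_j)f_j\|_\tau\le36(\delta\tau(f_j))^{1/2}.$$
The projections $w_jw_j^*$ are orthogonal, so summing squares gives the second part of (3.1).

Given $\tau$, choose $j$ with $\tau(c_j)<\delta/4$. By (3.2), $\delta\tau(1-f_j)\le\delta/4+\tau(e)$. Also $\tau(f_j)\le2\tau(e)$. Together these give $\tau(e)\ge\delta/2$.

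*Step 3: iteration.* Repeat Step 2 in $(1-e)A(1-e)$, with the compressions of $S$ and $D$. After $N$ rounds the remaining projection $r$ has $\tau(r)\le(1-\delta/2)^N$. Let $F$ be the direct sum of the algebras obtained and $Dr$, and let $\hat b$ be the sum of the approximants.

The errors from different rounds occupy different matrix blocks. Since $b$ is self-adjoint, (3.1) controls both off-diagonal blocks of each round. Therefore $\|b-\hat b\|_\tau^2\le5200\,\delta+(1-\delta/2)^N$. ∎

Given a finite set and $\delta>0$, call a projection $f$ *flat* if $fxf$ is within $\delta$ of $\mathbb Cf$ for each $x$ in the set. Every projection is a finite sum of flat ones: approximate the compressed real and imaginary parts, one after another, by elements with finite spectrum.

**Lemma 3.3.** *Let $p\in D$ be a projection, $S\subset A$ finite and $\varepsilon>0$. There are a finite-dimensional $F\supset D$ and a projection $f\in F$ with $f\le p$, $I_f=I_p$ and $\operatorname{dist}(bf,F)<\varepsilon$ for $b\in S$.*

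*Proof.* Let $S'$ consist of $S$, $S^*$ and the elements $b^*db'$, where $b,b'\in S$ and $d$ is a minimal projection of $D$. Write $p=\sum f_l$, where each $f_l$ is flat for $(S',\delta)$ and lies under a minimal projection of $D$.

Choose $f_l'\le f_l$ inductively by applying (R2), with very small thresholds, to
$$\sum_{j<l}\sum_{x\in S'}f_lxf_j'x^*f_l .$$
Then $f_l'xf_j'$ is as small as we please for $j\ne l$, and $f_l-f_l'$ lies in the ideal generated by the earlier $f_j'$. So $f=\sum f_l'$ generates $I_p$, and $fS'f$ lies within $2\delta$ of $N=\operatorname{span}\{f_l'\}$.

For each minimal $d\in D$, consider the row $X_d=((1-f)dbf)_{b\in S}$. The matrix $X_d^*X_d$ is within $O(\delta)$ of a positive matrix $\Lambda_d$ over $N$. Let $P_d$ be the spectral projection of $\Lambda_d$ for $[\eta,\infty)$, where $\eta$ is small and $\delta\ll\eta$.

The polar part $V_d$ of $X_dP_d$ has initial projection $P_d$ and final projection under $d(1-f)$. Moreover $X_d$ is close to $V_d\Lambda_d^{1/2}$. Hence $N$, $D$ and the entries of the $V_d$ generate a finite-dimensional algebra $F$. It approximately contains $bf=fbf+\sum_d(1-f)dbf$. ∎

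### 3.2. The approximation theorem

**Theorem 3.4.** *There are finite-dimensional subalgebras $F_1\subset F_2\subset\cdots$ and conditional expectations $\Theta_n:A\to F_n$ with the following properties. Every projection of $A$ is equivalent to one in $G=\bigcup F_n$. For every projection $p\in G$:*

*(a) $\sup_{\tau\in\mathcal T(pAp)}\|(b-\Theta_n(b))ap\|_\tau\to0$ for all $a,b\in A$;*

*(b) for large $n$ there are projections $f_n\in F_n$ with $f_n\le p$ and $I_{f_n}=I_p$, such that $\operatorname{dist}(bf_n,F_n)\to0$ for all $b\in A$.*

*Proof.* A finite-dimensional $F$, containing a projection $p$, can be enlarged to contain any one of the following:

1. a conjugate of a given projection;
2. an element $y$ with $\sup_{\tau\in\mathcal T(pAp)}\|(b-y)p\|_\tau\le\varepsilon$, for given $b$ and $\varepsilon$;
3. a projection $f$ as in Lemma 3.3, for given $S$ and $\varepsilon$.

The first is Lemma 3.1. For the others, let $(e^l_{ij})$ be matrix units of $F$ and $e=\sum_le^l_{11}$. Choose them so that $p$ is diagonal and dominates $e_{11}^l$ in each summand it meets. Any finite-dimensional subalgebra of $eAe$ containing the $e^l_{11}$ generates a finite-dimensional algebra with $F$. So (3) follows from Lemma 3.3, applied to matrix entries and the projection $pe$.

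For (2), choose a projection $q\in I_p\cap F'$ with $q\ge p$ and $qbp$ close to $bp$. Apply Lemma 3.2 to the matrix entries of $qbq$ in $qeAqe$, and keep $(1-q)F$ unchanged. The traces in question are uniformly bounded on $q$, because $q\le Np$ for some $N$.

These three properties persist under further enlargement. By a diagonal enumeration, we carry out all such tasks for countable dense sets of data and for all projections of $G$ up to conjugacy in $G$.

After the $n$th task has produced $F$, choose a partition of unity $(h_\nu)$ in $F'\cap A$. Take each $h_\nu$ in one summand of $F$ and flat for the matrix entries of the first $n$ terms of a dense sequence in $A$. Put $F_n=\bigoplus Fh_\nu$. Slicing each $h_\nu Ah_\nu$ with a state gives a conditional expectation $\Theta_n$ onto $F_n$. With sufficiently good flatness,
$$\|\Theta_n(b)-P_n(b)\|\to0\quad(b\in A),\qquad\text{where }P_n(b)=\sum_\nu h_\nu bh_\nu .$$

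The map $P_n$ is an average of conjugations by unitaries commuting with $F_{n-1}$. For $y,p\in F_{n-1}$ it follows that $\|(b-P_n(b))p\|_\tau\le2\|(b-y)p\|_\tau$. This proves (a) for $a=1$.

For general $a$, approximate $ap$ by $yp$ as in (2), and use $(b-\Theta_n(b))y=by-\Theta_n(by)$. Finally, (b) follows from (3). ∎

**Notation 3.5.** Put $\mathcal F=\prod F_n/\bigoplus F_n\subset A_\infty$ and $\Theta=(\Theta_n):A\to\mathcal F$. The set
$$\mathcal R=\{x\in\mathcal F:Ax\subset\mathcal F\}$$
is a closed right ideal of $\mathcal F$ with $A\mathcal R\subset\mathcal R$. It contains the projections $f=(f_n)$ of Theorem 3.4(b). Since the $\Theta_n$ are conditional expectations,
$$\Theta(a)x=ax\qquad(a\in A,\ x\in\mathcal R). \tag{3.3}$$

**Corollary 3.6.** *Let $S\subset A$ be finite and $\varepsilon>0$. There are a finite-dimensional $F\subset G$ with unit $r$ and an ideal-preserving completely positive contraction $\Psi:rAr\to A$ such that $\operatorname{dist}(rar,F)<\varepsilon$ and $\|\Psi(rar)-a\|<\varepsilon$ for $a\in S$.*

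*Proof.* We use [KR, Proposition 4.2]. Let $\mathscr K$ be a point-norm closed convex cone of completely positive maps on $A$, stable under $\chi\mapsto\sum_{i,j}b_i^*\chi(c_i^*\cdot c_j)b_j$. That result says that a completely positive map $\eta$ lies in $\mathscr K$ if, for each $a\ge0$, $\eta(a)$ is in the ideal generated by $\{\chi(a):\chi\in\mathscr K\}$.

Let $\mathscr K$ be the closure of the set of maps $A\to A_\infty$ of the form $a\mapsto\Psi(rar)$. Here $r\in\mathcal R$ is a projection, and $\Psi$ is induced by a bounded sequence of finite sums $x\mapsto\sum_lv_l^*xv_l$. The right ideal $\mathcal R$ has a left approximate unit of projections and is $A$-invariant. Hence $\mathscr K$ is a cone of the required kind.

For a projection $p\in G$, take $r=(f_n)$ and write $p=\sum_lv_l^*f_nv_l$ with $v_l\in f_nAp$. This gives $\chi\in\mathscr K$ with $\chi(p)=p$. So the ideal generated by $\{\chi(a)\}$ contains every projection of $\overline{AaA}$, and therefore contains $a$.

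Thus the inclusion $A\to A_\infty$ belongs to $\mathscr K$. Approximate it on $S\cup\{1\}$, take a large coordinate, and rescale slightly. ∎

## 4. Infinitesimal ideals

Throughout Sections 4 and 5, $A\in\mathcal C$ is unital and carries the structure of Theorem 3.4. The algebra $B$ is separable, stable and of real rank zero, with $V(B)$ almost unperforated. We fix a monoid homomorphism $\gamma:V(A)\to V(B)$. We write $E=B^{(k)}$ with $k\ge1$, and $E^+=E_\infty$.

### 4.1. Definition and first properties

**Definition 4.1.** For a projection $p\in A$, let $J(p)$ be the ideal of $E$ with
$$V(J(p))=\{v\in V(E):mv\le\gamma(p)\text{ for all }m\}.$$
Define $J^+(p)\subset E^+$ in the same way. Define $J_A(p)\subset A_\infty$ likewise, with $p$ in place of $\gamma(p)$.

Almost unperforation shows that this set is an order ideal, and that $J(p')\subset J(p)$ when $p'\in I_p$. It also shows:

**(J)** If the ideal generated by a projection $r\in E$ contains $\gamma(p)$, then every projection over $J(p)$ is subequivalent to $r$.

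Clearly $J(p)_\infty\subset J^+(p)$.

Suppose $x=(x_n)\in A_\infty p$ satisfies $\sup_{\tau\in\mathcal T(pAp)}\|x_n\|_\tau\to0$. By (R2), $x$ is approximated by elements $xg$, where $g=(g_n)$ consists of projections under $p$ whose traces tend uniformly to zero. By (R5), $g\in J_A(p)$, and hence $x\in J_A(p)$. Theorem 3.4(a) therefore gives
$$(b-\Theta(b))ap\in J_A(p)\qquad(a,b\in A,\ p\in G). \tag{4.1}$$

Call a projection of $E$ *coordinatewise full for $p$* if it is represented by projections each of which generates $I_{\gamma(p)}$.

**Lemma 4.2.** *Let $K$ be an ideal of $E$ containing a projection that is coordinatewise full for $p$. If $\gamma(p)\in K+J(p)$, then $\gamma(p)\in K$.*

*Proof.* Put $y=\gamma(p)$. We have $y\le u+v$ with $u\in V(K)$ and $2v\le y$, and we may assume $u$ dominates the given projection. Then $2y\le2u+y$, so $(m+1)y\le2mu+y$ for all $m$.

At each coordinate $s$, we have $y\le mu_s$ for some $m$. Hence $(m+1)y\le3mu_s$, and $y\le3u_s$. Thus $y\le3u$. ∎

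### 4.2. KK-theory of the infinitesimal ideals

**Notation 4.3.** From now on, $Y$ ranges over the finite sets of pairs $(p,d)$, where $p$ is the class of a projection in $A$ and $d\ge1$. We require $(1,1)\in Y$, so $A[\varnothing]=0$ and only non-empty $T$ matter. Fix an exhausting sequence $Y_1\subset Y_2\subset\cdots$. We make $A$, $E$ and $J=J(1)$ into $Y$-algebras by
$$A_{(p,d)}=A^{[d]}(p),\qquad E_{(p,d)}=B^{[d]}(\gamma(p))^{(k)},\qquad J_{(p,d)}=J(p).$$
A family of classes indexed by $Y$ is *coherent* if it is compatible with forgetting ideals.

**Proposition 4.4.**

*(a) If a coherent family $\xi_Y\in\mathrm{KK}(Y;A,J)$ becomes zero in every $\mathrm{KK}(Y;A,E)$, then it becomes zero in every $\mathrm{KK}(Y;A,J^+)$.*

*(b) If a coherent family $\beta_Y\in\mathrm{KK}(Y;A,E/J)$ vanishes on all the groups $\mathrm K_0(A_T)$, then it becomes zero in every $\mathrm{KK}(Y;A,E^+/J^+)$.*

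*Proof.* Fix $Y$. For $n$ larger than every $d$ occurring in $Y$, define the $Y$-algebra $E^n$ by $E^n_{(p,d)}=B^{[n]}(\gamma(p))^{(k)}$. Then $J\subset E^n\subset E$. Put
$$C=\prod_nE^n\Big/\bigoplus_nE^n,\qquad J'_i=J^+_i\cap C_i ,$$
so that $J\subset J'\subset C\subset E^+$.

*Step 1: the type I part.* Enlarge $Y$ to $Y'$ by adding $(p,n)$ for each $(p,d)\in Y$, and define $E^n$ over $Y'$ by the same formula. Let $T\subset Y'$. There are two cases.

- If $(p,d)\in T$ always implies $(p,n)\in T$, then $E_T=E^n_T$.
- Otherwise $A[T]$ is a subquotient of some $I_p/A^{[n]}(p)$. By Lemma 2.3 it is KK-equivalent to a direct sum of copies of $\mathbb C$.

In both cases, Lemma 2.3 shows that $E_T/E_T^n$ is an iterated sequence algebra of an AF algebra. So its $\mathrm K_1$-group vanishes. Likewise $\mathrm K_1(E_T^+/C_T)=0$ for non-empty $T\subset Y$.

The filtration now gives $\mathrm{KK}^1(Y';A,E/E^n)=0$, and Lemma 2.9(a) applies to $E/E^n$. By coherence, $\xi_Y$ becomes zero in $\mathrm{KK}(Y;A,E^n)$, and $\beta_Y$ becomes zero in $\mathrm{KK}(Y;A,E/E^n)$. This holds for every large $n$. By Lemma 2.9(b),
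$$\xi_Y=0\text{ in }\mathrm{KK}(Y;A,C),\qquad\beta_Y=0\text{ in }\mathrm{KK}(Y;A,E^+/C). \tag{4.2}$$

*Step 2: the rational part.* Fix a non-empty $T\subset Y$. We claim that $\mathrm K_1(C_T/J'_T)=0$, and that $\mathrm K_0(C_T/J'_T)$ is a rational vector space. We also claim that the latter is generated by the images of homomorphisms $\mathcal Q\to C_T$, where $\mathcal Q$ is the universal UHF algebra.

Let $e=(e_s)\in C_T$ be a projection. By Lemma 2.5 and (W1), there are $g_s\le e_s$, generating the same ideal as $e_s$, with
$$\lfloor n(s)/2\rfloor\,g_s\le\gamma(p)\qquad\text{for all }(p,d)\in T .$$
Then $g=(g_s)\in J'_T$. Call $g$ a *small copy* of $e$.

If $x+e=y+e$ in $V(C_T)$, Lemma 2.6 applied coordinatewise gives $x+g=y+g$. Hence $\mathrm K_0(J'_T)\to\mathrm K_0(C_T)$ is injective, and $V(C_T/J'_T)$ is cancellative.

By (R4), each unitary of $e_sBe_s$ is connected, by a path of uniformly bounded length, to $v_s+e_s-g_s$ with $v_s$ a unitary of $g_sBg_s$. So $\mathrm K_1(J'_T)\to\mathrm K_1(C_T)$ is onto. Therefore $\mathrm K_1(C_T/J'_T)=0$.

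Suppose $mx+j=my+j'$ with $x,y\in V(C_T)$ and $j,j'\in V(J'_T)$. Let $g$ be a small copy of $x$. At coordinate $s$, choose a multiple $N$ of $m$ with $x_s\le Ng_s$. Then $(N+1)x_s\le N(y_s+j'_s+g_s)$. Hence $x\le y$ modulo $J'_T$. By symmetry and cancellation, $x=y$ modulo $J'_T$. So $\mathrm K_0(C_T/J'_T)$ is torsion-free.

Finally, let $m(s)$ be the largest factorial not exceeding $\sqrt{n(s)}$. By (W1), $e_s=m(s)y_s+r_s$ with $r_s\le m(s)g_s$, and then $(r_s)\in J'_T$. The projection $(m(s)y_s)$ is the unit of a homomorphic image of $\mathcal Q$. This proves the claim.

*Step 3: conclusion.* By the UCT and Step 2,
$$\mathrm{KK}^i(A[T],C_T/J'_T)=\operatorname{Hom}(\mathrm K_i(A[T]),\mathrm K_0(C_T/J'_T)).$$
For (b), (4.2) shows that the image of $\beta_Y$ in $\mathrm{KK}(Y;A,E^+/J')$ comes from $\mathrm{KK}(Y;A,C/J')$. The map $\mathrm K_0(C_T/J'_T)\to\mathrm K_0(E^+_T/J'_T)$ is injective, because $\mathrm K_1(E_T^+/C_T)=0$. So any such preimage vanishes on $\mathrm K_0$, and is zero by Lemma 2.9(a).

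For (a), by (4.2) it suffices to show that $\mathrm{KK}^1(Y;A,C)\to\mathrm{KK}^1(Y;A,C/J')$ is onto.

Consider countable families of homomorphisms $\mathcal Q\to C_T$, with $T$ varying. Each family defines a $Y$-algebra $R$ and an equivariant map $R\to C\otimes\mathcal K$. Here $R$ is the direct sum of the copies of $\mathcal Q$, and a copy labelled $T$ lies in $R_i$ exactly when $i\in T$. We show by induction on $j$ that each $\zeta\in\mathrm{KK}^1(Y;A^j,C/J')$ comes from $\mathrm{KK}^1(Y;A^j,R)$ for some such $R$.

Lift the restriction of $\zeta$ to $A^{j-1}$. By Lemma 2.9(a), applied to $R$, the lift extends to $A^j$. The remaining error comes from a homomorphism
$$\mathrm K_1(A[T_j])\to\mathrm K_0(C_{T_j}/J'_{T_j}).$$
After adding countably many summands to $R$, its range lies in the image of $\mathrm K_0(R_{T_j})$. It then lifts, since both groups are rational vector spaces. ∎

## 5. Existence and uniqueness of homomorphisms

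We pass freely from $E$ to $E^+$, and call this *raising the level*. It will be done only finitely many times in each proof.

### 5.1. Tracial lifts and absorption

**Definition 5.1.** A *tracial lift* is a homomorphism $\sigma:C_0(0,1]\otimes A\to E$ with the following property. For each projection $p\in G$ there is a projection $q\in E$ of class $\gamma(p)$ such that, for all $h\in C_0(0,1]$:

**(L1)** $\sigma(h\otimes p)-h(1)q\in J(p)$;

**(L2)** if $h(1)\ne0$, then $q$ lies in the ideal generated by $\sigma(h\otimes p)$.

With $t$ the coordinate function, put
$$\hat\sigma(a)=\sigma(\min(2t,1)\otimes a),\qquad\mathcal U=\overline{\sigma(C_0(\tfrac12,1]\otimes A)E},\qquad\mathcal H=\overline{\sigma(C_0(0,\tfrac12)\otimes A)E}.$$
Then $\mathcal H^*\mathcal U=0$, and $\hat\sigma$ acts on $\mathcal U$ as a unital representation.

By (L1), multiplication in $A$ defines a representation $\rho$ on $\mathcal H$, which is a $Y$-representation over $J$ for every $Y$. On $\mathcal H$ we have $\hat\sigma(a)=\hat\sigma(1)\rho(a)$.

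**Lemma 5.2.** *Let $\Theta':A\to E$ be a completely positive contraction with range in a separable subalgebra $P$. Suppose it is multiplicative modulo an ideal $N$ of $P$. Suppose also that, for each projection $p\in G$:*

- *$\Theta'(p)$ is a projection of class $\gamma(p)$;*
- *$N\Theta'(p)\subset J(p)$;*
- *$N$ annihilates a subprojection of $\Theta'(p)$ that is coordinatewise full for $p$.*

*Let $(e_m)$ be an approximate unit of $N$, quasicentral in $P$. Then $\sigma(h\otimes a)=(h(1-e_m)\Theta'(a))_m$ defines a tracial lift in $E^+$, and $N$ annihilates its range.*

*Proof.* Quasicentrality makes $\sigma$ a homomorphism annihilated by $N$. Since $h(1-e_m)-h(1)\in N$, condition (L1) holds with $q=\Theta'(p)$. If $f$ is the given subprojection, then $\sigma(h\otimes p)f=h(1)f$. So (L2) follows from Lemma 4.2. ∎

**Lemma 5.3.** *Let $\sigma$ be a tracial lift, and let $u\in\mathcal M(B)^{(k)}$ be an isometry such that $u^*$ annihilates its range. Let $\pi_n$ be a $Y_n$-representation over $J$ on $\mathcal H_n\subset E$, and put $\pi=(\pi_n)$. For every separable subset $\mathcal X\subset\prod\mathcal H_n/\bigoplus\mathcal H_n$ there is $s=(s_n)\in E^+$, with $s_n\in\mathcal U+uE$, such that*
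$$s^*s\xi=\xi,\qquad\hat\sigma(a)s\xi=s\pi(a)\xi\qquad(a\in A,\ \xi\in\mathcal X).$$

*Proof.* We may assume $\mathcal X$ is $\pi$-invariant. Choose positive contractions $e_n\in\mathcal K(\mathcal H_n)$ such that $e=(e_n)$ fixes $\mathcal X$. Put $\eta_n(a)=e_n\pi_n(a)e_n$.

Given a finite set $S\ni1$ and $\varepsilon>0$, take $F,r,\Psi$ from Corollary 3.6. For large $n$, we have $\eta_n(I_p)\subset J(p)$ for every minimal projection $p\in F$.

Fix a summand of $F$, with matrix units $(e_{ij})$. The matrix $(\eta_n\Psi(e_{ij}))_{ij}$ is positive over $J(e_{11})$. So it equals $(y_i^*y_j)_{ij}$ for columns $y_i$ over $J(e_{11})$. Choose a projection $g$ over $J(e_{11})$ with $gy_i$ as close to $y_i$ as we please.

Let $h\in C_0(\frac12,1]$ be positive with $h(1)=1$. By (L2), the hereditary subalgebra generated by $\sigma(h\otimes e_{11})$ contains a projection whose ideal contains $\gamma(e_{11})$. By (J), there is a row $w$ with $w^*w=g$ and $ww^*$ under that projection.

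Let $v_n$ be the sum of the elements $\hat\sigma(e_{i1})wy_i$, over all $i$ and all summands. Then $v_n\in\mathcal U$ and $v_n=\hat\sigma(r)v_n$. Also $v_n^*\hat\sigma(x)v_n$ is as close as we please to $\eta_n\Psi(x)$ on the unit ball of $F$. Hence $v_n^*\hat\sigma(a)v_n$ is within $O(\varepsilon)$ of $\eta_n(a)$ for $a\in S$.

Letting $S$ grow and $\varepsilon$ decrease slowly with $n$, we obtain $v\in E^+$ with
$$v^*\hat\sigma(a)v=e\pi(a)e,\qquad\hat\sigma(1)v=v .$$
Expanding $|\hat\sigma(a)v\xi-v\pi(a)\xi|^2$ gives zero for $\xi\in\mathcal X$. Take $s=v+u(1-\pi(1))e$. ∎

**Lemma 5.4.** *Let $\sigma$ and $\pi_n$ be as in Lemma 5.3. Let $\kappa_n:A\to\mathcal K(\mathcal H\oplus\mathcal H_n)$ be uniformly bounded, $*$-preserving, $Y_n$-equivariant linear maps. Suppose the maps $\Phi_n=(\hat\sigma\oplus\pi_n)+\kappa_n$ are asymptotically multiplicative, and put $\kappa=(\kappa_n)$. Then $s$ in Lemma 5.3 can be chosen so that, with the row $W=(1,s)$,*
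$$\theta(a)=\hat\sigma(a)+W\kappa(a)W^*$$
*is a homomorphism $A\to E^+$ and $\theta\circ\mathrm{ev}_1$ is a tracial lift.*

*Proof.* The columns of the matrices $\kappa(a)$ lie in a separable $(\rho\oplus\pi)$-invariant subset $\mathcal X$ of $\prod(\mathcal H\oplus\mathcal H_n)/\bigoplus(\mathcal H\oplus\mathcal H_n)$. Apply Lemma 5.3 to $\pi_n\oplus(\rho\oplus\pi_n)$. Let $s$ and $s'$ be the parts of the resulting element belonging to the first and second summands.

Both are orthogonal to $\mathcal H$. Hence $W$ and $s'$ preserve inner products on $\mathcal X$, and $W\mathcal X\perp s'\mathcal X$. Moreover $\hat\sigma(a)W\xi=W(\hat\sigma\oplus\pi)(a)\xi$ for $\xi\in\mathcal X$. With $\Phi=(\Phi_n)$, it follows that
$$\theta(ab)-\theta(a)\theta(b)=W\big(\Phi(ab)-\Phi(a)\Phi(b)\big)W^*=0.$$
Here we use that the multiplicative defect of $\hat\sigma$ lies in $\mathcal K(\mathcal H)$. Equivariance gives $\theta(p)-\hat\sigma(p)\in J^+(p)$, which proves (L1).

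Let $K$ be the ideal generated by $\theta(p)$. For $\xi\in\mathcal X$,
$$\theta(p)W\xi=W\Phi(p)\xi,\qquad\theta(p)s'\xi=s'(\rho\oplus\pi)(p)\xi .$$
So $\Phi(p)\xi$ and $(\rho\oplus\pi)(p)\xi$ have entries in $K$. Hence so does $\kappa(p)\xi$. Taking for $\xi$ the columns of $\kappa(p)$ shows that $\kappa(p)\in M_2(K)$. Thus $\hat\sigma(p)\in K$, which proves (L2). ∎

### 5.2. Uniqueness

**Theorem 5.5.** *Let $\phi,\psi:A\to B^{(j)}$, $j\ge0$, be homomorphisms that both induce $\gamma$. Suppose there is $k\ge\max(j,1)$ such that $[\phi]=[\psi]$ in $\mathrm{KK}(Y;A,B^{(k)})$ for all $Y$. Then $\phi$ and $\psi$ are approximately unitarily equivalent.*

*Proof.* It suffices to obtain unitary equivalence at some higher level, since unitaries lift. As both maps induce $\gamma$, there are unitaries $u_n\in\widetilde E$ with $u_n\phi(x)u_n^*=\psi(x)$ for $x\in F_n$. Define $\phi',\psi:A_\infty\to E^+$ by
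$$\phi'((x_n))=(u_n\phi(x_n)u_n^*),\qquad\psi((x_n))=(\psi(x_n)).$$
These maps agree on $\mathcal F$ and send $J_A(p)$ into $J^+(p)$. Raise the level.

For $p\in G$ and $a,b\in A$, (4.1) shows that $apb-\Theta(a)p\Theta(b)\in J_A(p)$. Therefore
$$\phi'(x)-\psi(x)\in J(p)\qquad(x\in I_p). \tag{5.1}$$

Let $P=C^*(\phi'(A),\psi(A))$, and let $N$ be the ideal of $P$ generated by the differences $\phi'(a)-\psi(a)$. By (5.1) and induction on the length of words, $N\psi(I_p)$ and $N\phi'(I_p)$ lie in $J(p)$. So $(\phi',\psi)$ is a Cuntz pair over $J$ on $\overline{NE}$, for every $Y$. Its class becomes $[\phi]-[\psi]=0$ over $E$. By Proposition 4.4(a), after raising the level its class over $J$ is zero for every $Y$.

Since $A\mathcal R\subset\mathcal R\subset\mathcal F$, the ideal $N$ annihilates $\psi(\mathcal R)$. By Theorem 3.4(b), Lemma 5.2 applies with $\Theta'=\psi|_A$. Raising the level again, we obtain a tracial lift $\sigma$ annihilated by $N$. Both $\phi'(a)$ and $\psi(a)$ act on $\mathcal U$ as $\hat\sigma(a)$.

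Lemma 2.11(a) gives $Y_n$-representations $\pi_n$ over $J$ and a unitary $1+x$, with $x\in M_2(E^+)$, such that
$$(1+x)(\phi'\oplus\pi)(a)=(\psi\oplus\pi)(a)(1+x)\qquad(a\in A).$$
The coordinates of $x$ are compact operators on $\overline{NE}\oplus\mathcal H_n$.

Apply Lemma 5.3 with $\mathcal X$ containing the lower entries of $x$ and $x^*$, and with $u^*P=0$. Then $Ns_n=0$. Put $W=(1,s)$. On the columns of $x$ and $x^*$, the row $W$ preserves inner products. On these columns it also intertwines $\phi'\oplus\pi$ with $\phi'$, and $\psi\oplus\pi$ with $\psi$.

Hence $w=1+WxW^*$ is a unitary, and
$$w\phi'(a)-\psi(a)w=W\big[(1+x)(\phi'\oplus\pi)(a)-(\psi\oplus\pi)(a)(1+x)\big]W^*=0.\qquad∎$$

### 5.3. Existence

**Definition 5.6.** A *datum* for $\gamma$ is a coherent family $\alpha_Y\in\mathrm{KK}(Y;A,B_\infty)$ with two properties.

- For each projection $p\in A_T$, it sends $[p]$ to $[\gamma(p)]$ in $\mathrm K_0((B_\infty)_T)$.
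- It is fixed by every reparametrization $\nu^*:(b_n)\mapsto(b_{\nu(n)})$, where $\nu(n)\to\infty$.

A homomorphism $\phi:A\to B^{(j)}$ *realizes* the datum if it induces $\gamma$ and, for some $k$, we have $[\phi]=\alpha_Y$ in $\mathrm{KK}(Y;A,B^{(k)})$ for all $Y$.

Approximately unitarily equivalent maps are unitarily equivalent one level higher. So they realize the same data.

**Theorem 5.7.** *Every datum is realized by a homomorphism $A\to B$.*

*Proof. Step 1: a tracial lift.* Choose homomorphisms $F_n\to B$ inducing the composites $V(F_n)\to V(A)\to V(B)$. They define $\Gamma:\mathcal F\to B_\infty$. The ideal $\mathcal F\cap J_A(p)$ is generated by its projections, so $\Gamma$ maps it into $J(p)$.

Let $N_0$ be the ideal of $C^*(\Theta(A))$ generated by the elements $\Theta(ab)-\Theta(a)\Theta(b)$. By (4.1) and induction on the length of words, $N_0p\subset J_A(p)$ for $p\in G$. By (3.3), $N_0\mathcal R=0$. Lemma 5.2, applied to $\Gamma\Theta$ and $\Gamma(N_0)$, gives a tracial lift $\sigma$.

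*Step 2: a homomorphism.* For $x\in\Sigma A=C_0((0,1),A)$, the formula $t\mapsto\sigma(x(t\,\cdot))$ defines an element of the mapping cone of $J\subset E$. This gives a coherent family $[\sigma]\in\mathrm{KK}(Y;A,E/J)$. Its boundary in $\mathrm{KK}^1(Y;A,J)$ is $[\sigma|_{\Sigma A}]$.

By (L1), $[\sigma]$ and the image of $\alpha_Y$ agree on every $\mathrm K_0(A_T)$. By Proposition 4.4(b), they are equal after raising the level. Exactness gives $[\sigma|_{\Sigma A}]=0$ for every $Y$.

Put $h=\hat\sigma(1)$. Up to sign, this class is represented by the odd cycle
$$a\mapsto\begin{pmatrix}h&(h-h^2)^{1/2}\\(h-h^2)^{1/2}&1-h\end{pmatrix}\rho(a)$$
on $\mathcal H\oplus\mathcal H$, whose upper left corner is $\hat\sigma$. Lemma 2.11(b) now supplies the hypotheses of Lemma 5.4. Raising the level, we obtain a homomorphism $\theta:A\to E$ such that $\theta\circ\mathrm{ev}_1$ is a tracial lift.

*Step 3: correcting the class.* By (L1), the image of $\alpha_Y-[\theta]$ in $\mathrm{KK}(Y;A,E/J)$ vanishes on $\mathrm K_0$. By Proposition 4.4(b), after raising the level, $\alpha_{Y_n}-[\theta]$ is represented by a Cuntz pair $(\pi_n^+,\pi_n)$ over $J$.

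Apply Lemma 5.4 to $\theta\circ\mathrm{ev}_1$, for which $\mathcal H=0$, with $\kappa_n=\pi_n^+-\pi_n$. This gives a homomorphism
$$\phi=\theta+s(\pi^+-\pi)s^*:A\to E^+ .$$

Fix $Y$. Restrict $(\pi^+,\pi)$ to the invariant submodule generated by the ranges of its differences. The element $s$ carries this pair isomorphically onto the corresponding restriction of $(\phi,\theta)$. So $[\phi]-[\theta]=[\pi^+,\pi]$ in $\mathrm{KK}(Y;A,E^+)$.

For all large $n$, the pair $(\pi_n^+,\pi_n)$ has class $\alpha_Y-[\theta]$. By Lemma 2.9(b), $[\pi^+,\pi]$ is the image of this constant class. Hence $[\phi]=\alpha_Y$.

For a projection $p\in G$, (L1) and (L2) show that $\phi(p)$ and $\gamma(p)$ generate the same ideal. They also have the same class in $\mathrm K_0$ of the iterated sequence algebra of $I_{\gamma(p)}$. Lemma 2.6, applied coordinatewise, shows that they are equivalent. Such projections $p$ generate $V(A)$, so $\phi$ realizes the datum.

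*Step 4: lowering the level.* Suppose $\phi:A\to B^{(j+1)}$ realizes the datum. After a unitary conjugation, $\phi(1)=e\in B$.

Every reparametrization $\nu^*$ of the outermost index fixes the datum. This is automatic for $j\ge1$ and is assumed for $j=0$. By Theorem 5.5, $\nu^*\phi$ is approximately unitarily equivalent to $\phi$. The unitaries may be taken in $(eBe)^{(j+1)}$.

By [Ga1, Theorem 4.3], a homomorphism from a separable algebra into the sequence algebra of a unital algebra $C$, if approximately unitarily equivalent to all its reparametrizations, is approximately unitarily equivalent to a homomorphism into $C$. So the datum is realized in $B^{(j)}$. Repeat until $j=0$. ∎

## 6. Classification

### 6.1. Main classification theorem

*Proof of Theorem 1.1.* Necessity is clear. For sufficiency, assume $A$ and $B$ are stable. Let $\alpha$ be invertible and compatible with $\gamma$, and let $(e_m)$ be an increasing approximate unit of projections in $A$.

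The ideals $A^{[d]}(p)$ and $B^{[d]}(\gamma(p))$ correspond to the same open subset of $X$. So $\alpha$ restricts to a datum on each corner $e_mAe_m\in\mathcal C$. Theorem 5.7 gives homomorphisms $\phi_m:e_mAe_m\to B$ realizing these data.

By Theorem 5.5, the restriction of $\phi_{m+1}$ is approximately unitarily equivalent to $\phi_m$. After unitary conjugations, the $\phi_m$ converge to a homomorphism $\phi:A\to B$ that realizes $\alpha$ on every corner. In the same way, we obtain $\psi:B\to A$ realizing $\alpha^{-1}$ on every corner.

Fix a corner $eAe$, and let $\iota$ denote inclusion into a sufficiently high iterated sequence algebra. Then $\iota\psi=\psi^{(k)}\iota$. Also $I_{\gamma(e)}$ is $\mathrm{KK}(Y)$-equivalent to its full corner at $\gamma(e)$, on which $[\iota\psi]=[\iota]\circ\alpha^{-1}$. Hence, on $eAe$,
$$[\iota\psi\phi]=[\psi^{(k)}]\circ[\iota\phi]=[\psi^{(k)}]\circ[\iota]\circ\alpha=[\iota\psi]\circ\alpha=[\iota].$$
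By Theorem 5.5, $\psi\phi$ is approximately unitarily equivalent to $\mathrm{id}_A$. Likewise $\phi\psi$ is approximately unitarily equivalent to $\mathrm{id}_B$.

Elliott's intertwining argument gives an isomorphism approximately unitarily equivalent to $\phi$, and it induces $\gamma$. In the unital case it sends $1_A$ to a projection equivalent to $1_B$, so the corners are isomorphic. ∎

### 6.2. Completeness of the latticed total K-theory

By [ALL, Sections 3 and 4], an isomorphism $\underline V(A)\cong\underline V(B)$ gives an isomorphism $\gamma:V(A)\to V(B)$ and $\Lambda$-isomorphisms
$$\lambda_I:\underline{\mathrm K}(I)\to\underline{\mathrm K}(\gamma(I))$$
for all ideals $I$. They commute with inclusions and agree with $\gamma$ on projections. In particular, hypotheses (1) and (2) of Theorem 1.3 pass from $A$ to $B$.

*Proof of Theorem 1.3.* Only sufficiency needs proof, and we may assume $A$ and $B$ are stable. The unital statement follows as in Theorem 1.1.

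In case (2), Bentmann's theorem [Be] lifts the isomorphisms on $\mathrm K_*(A(U_x))$ to a $\mathrm{KK}(X)$-equivalence. Here $U_x$ is the smallest open neighbourhood of $x\in X$. By refinement, these groups generate $\mathrm K_0$ of every ideal. So the equivalence is compatible with $\gamma$, and Theorem 1.1 applies.

In case (1), let $A'$ be a unital corner of $A$, and put $E=B_\infty$. We claim that $\mathrm{KK}(Y;A',E)$ is isomorphic to the group of families of $\Lambda$-linear maps $\underline{\mathrm K}(A'_T)\to\underline{\mathrm K}(E_T)$ commuting with inclusions.

Each $\mathrm K_i(E_T)$ has the form $\prod H/\bigoplus H$, so it is algebraically compact [Fu, §42]. The universal multicoefficient theorem [DL] therefore gives
$$\mathrm{KK}(A'[T],E_T)=\operatorname{Hom}_\Lambda(\underline{\mathrm K}(A'[T]),\underline{\mathrm K}(E_T)),$$
and similarly in odd degree.

By K-purity, the extensions in the filtration of $A'$ are short exact on total K-theory. Their boundary classes thus act as zero on total K-theory. By the last formula, the connecting maps in $\mathrm{KK}^*(Y;\,\cdot\,,E)$ vanish. The claim follows by induction and the five lemma.

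By the claim, $\lambda$ defines a datum on each corner. Coherence and invariance under reparametrization follow from injectivity in the claim. As in the proof of Theorem 1.1, we obtain $\phi:A\to B$ and $\psi:B\to A$ realizing the data of $\lambda$ and $\lambda^{-1}$.

The maps $\underline{\mathrm K}(I)\to\underline{\mathrm K}(I^{(k)})$ are injective. So $\phi$ and $\psi$ induce $\lambda$ and $\lambda^{-1}$ on ideals generated by a projection, and by continuity on all ideals. By the claim and Theorem 5.5, both composites are approximately unitarily equivalent to the identity. Elliott's intertwining argument finishes the proof. ∎

**Corollary 6.1.** *Homotopy equivalent algebras in $\mathcal C$ are stably isomorphic.*

*Proof.* A homotopy preserves classes of projections, and hence ideals. So a homotopy equivalence gives an isomorphism $\gamma$ and a compatible $\mathrm{KK}(X)$-equivalence. ∎

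**Remark 6.2.** We do not claim that $\underline V$ is complete on all of $\mathcal C$; compare [AEGL]. Theorem 1.1 reduces completeness on any subclass to lifting isomorphisms of $\underline V$ to $\mathrm{KK}(X)$-equivalences, a question in homological algebra. Theorems 1.2 and 3.4 do not use the UCT.
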